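\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\RR{\mathbb R}
\def\CC{\mathbb C}
\def\WW{\mathcal W}
\def\eps{\varepsilon}
\def\dx{\partial_x}
\def\dt{\partial_t}
\def\tilde{\widetilde}
\def\jl{\langle\lambda\rangle}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sech}{sech}

\title[Locality of the semiclassical focusing NLS limit]{On the semiclassical limit of the focusing nonlinear Schr\"odinger equation with locally analytic data}
\author{Claude}
\date{Autonomous unpublished manuscript}

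\begin{document}

\begin{abstract}
We show that the semiclassical limit of the focusing cubic Schr\"odinger equation on the line is local in space, even though the limiting system is elliptic. If two WKB data of finite smoothness coincide on an interval, then the solutions differ by a power of $\eps$ in a triangle over this interval, uniformly in time. If the amplitude and the velocity are real-analytic near a point, and only have derivatives of bounded variation elsewhere, then the WKB approximation holds in an $\eps$-independent neighborhood of that point. Away from the vacuum, analyticity at the point is also necessary.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper concerns the semiclassical limit of the focusing nonlinear Schr\"odinger (NLS) equation for data that are not globally analytic. Three features make this limit delicate:
\begin{itemize}
\item the formal limit is the Cauchy problem for an elliptic system,
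\item errors of wavelength $\eps$ may be amplified by a factor $e^{ct/\eps}$, and
\item the speed of propagation is infinite, so a loss of smoothness at one point is felt everywhere at once.
\end{itemize}

\subsection{The semiclassical focusing NLS equation}
We consider
\begin{align}
&i\eps\dt\psi+\frac{\eps^2}{2}\dx^2\psi+|\psi|^2\psi=0, \label{eq:NLS}\\
&\psi(x,0)=A(x)e^{iS(x)/\eps} \label{eq:data}
\end{align}
for $(x,t)\in\RR^2$, where $A$ and $S$ are real-valued and $0<\eps\le1$. The WKB ansatz $\psi\approx ae^{i\phi/\eps}$ leads to
\begin{align}
\dt\phi+\frac12(\dx\phi)^2=a^2,\qquad
\dt a+\dx\phi\,\dx a+\frac12a\,\dx^2\phi=0,\qquad (a,\phi)|_{t=0}=(A,S).
\label{eq:WKB}
\end{align}
The density $\rho=a^2$ and the velocity $u=\dx\phi$ then obey the Euler equations with negative pressure,
\begin{align}
\dt\rho+\dx(\rho u)=0,\qquad \dt u+u\dx u-\dx\rho=0,
\label{eq:Euler}
\end{align}
whose characteristic speeds $u\pm i\sqrt\rho$ are not real for $\rho>0$.

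If $A$ and $S$ are real-analytic near $x_0$, the Cauchy--Kowalewski theorem solves \eqref{eq:WKB} near $(x_0,0)$, regardless of the data elsewhere. The question we study is the following. {\em Does this local solution describe the solution of \eqref{eq:NLS}--\eqref{eq:data}, when the data are not analytic on the rest of the line?}

\subsection*{Summary of previous results}
The WKB approximation was justified on an $\eps$-independent time interval by G\'erard~\cite{Gerard} on the torus and by Thomann~\cite{Thomann} on the whole space (cf.~also \cite{CarlesGallo}). These works do not use integrability, but they assume that the data are analytic everywhere, with a uniform radius.

The inverse scattering method~\cite{ZS} gives more for special analytic data, including the oscillations that appear after the WKB solution breaks down. We refer to \cite{KMM} for soliton ensembles, to \cite{TVZ} for a family with nonzero phase, and to \cite{BT} for the gradient catastrophe. Progress on the direct spectral problem, including non-analytic amplitudes, is reviewed in~\cite{FHK}. The numerical experiments in \cite{CM} show that the limit is very sensitive to the analytic properties of the data, and the stability of the breaking curves under changes of the data is raised in the final remarks of~\cite{KMM}.

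For non-analytic data, Jenkins and McLaughlin~\cite{JM} point out that the behavior is unclear even for small fixed times, since oscillations of arbitrarily high genus could be present from the start. They analyze the square barrier $q\mathbf 1_{[-L,L]}$, whose scattering data are explicit. It remains a plane wave, up to a slow phase, in the triangle $|x|+2\sqrt2\,qt<L$, and oscillations set in across the sides of this triangle. The same speed appears in the long-time behavior of localized perturbations of a plane wave~\cite{BM}.

For $\eps=1$, a global flow for non-decaying data was recently constructed in~\cite{KWXZ}, together with a local approximation by solutions with truncated data. The constants there depend on the length of the time interval through a compactness argument. In that normalization, our problem concerns times of order $1/\eps$.

\subsection*{Main results}
We answer the above question in the affirmative. It suffices that $A'$ and $S''$ are integrable and of bounded variation. Then
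\[
\psi=ae^{i\phi/\eps}+O(\eps)
\]
pointwise, in an $\eps$-independent neighborhood of every point of analyticity (cf.~Theorems~\ref{thm:WKB:particular} and~\ref{thm:WKB:general}). For piecewise analytic data, the failure of the WKB approximation is thus initially confined to cones issuing from the junction points. Away from the vacuum, the approximation holds near a point if and only if the data are analytic there (cf.~Corollary~\ref{cor:iff}).

Behind this is a finite speed of propagation, which needs no analyticity and persists after breaking. Data with $n$ derivatives that coincide on an interval yield solutions that differ by $O(\eps^{n-1})$ in a triangle, uniformly in time (cf.~Theorem~\ref{thm:cone}). When the data are constant on the interval, we obtain the speed $2\sqrt2\,q$ of~\cite{JM} for a large class of data outside it (cf.~Theorem~\ref{thm:plateau}). To our knowledge, these are the first results for non-analytic data, on an $\eps$-independent time interval, that require no explicit knowledge of the scattering data.

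The difficulty is that a point of finite smoothness emits fast waves whose size is a power of $\eps$, and these enter the analytic region immediately. Even if $\psi$ is known to be bounded, an energy estimate controls their effect only by $\eps^ke^{Ct/\eps}$, which is useless after a time of order $\eps|\log\eps|$. On the other hand, the inverse scattering approach calls for exponentially precise information on about $1/\eps$ eigenvalues, and this is not available for general data.

We overcome this as follows. We write the difference of two solutions as an integral over a closed curve that surrounds the eigenvalues, and over two real rays. The fast waves live on the rays, where the time evolution of the Lax pair is unitary, so they are never amplified. On the curve there is exponential growth, which we bound by the maximum principle in the spectral variable. There the Weyl functions depend exponentially weakly on distant data, and this decay beats the growth inside a triangle. Lastly, we construct a local analytic approximate solution and its eigenfunctions, and insert them in the same formula.

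Several ingredients are borrowed. Enclosing the eigenvalues in a large circle goes back to Zhou~\cite{Zhou}, and the use of the entire fundamental matrix inside the circle is due to Bilman and Miller~\cite{BilmanMiller}. Weyl functions and their asymptotics near the real axis are used to construct the flow in~\cite{KWXZ}. Their exponentially weak dependence on distant data is familiar from the local Borg--Marchenko theorem~\cite{Simon}. The approximate solution is a local variant of those in \cite{Gerard,Thomann}, written in the variables of Grenier~\cite{Grenier}. An analytic construction without lateral boundary conditions is combined with a domain of dependence argument in~\cite{KMVW}, for the Prandtl and hydrostatic Euler equations, where the finite speed comes from transport.

\section{The main results on the domain of dependence}\label{sec:cone}

\subsection{Finite speed of propagation}
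Let $n\ge2$ be an integer and $\kappa,N>0$. We denote by $\WW_n(\kappa,N)$ the set of real pairs $(A,S)$, with $A\in L^2(\RR)$ and $S\in C^1(\RR)$, such that
\begin{align}
|A|+\frac12|S'|\le\kappa,\qquad
\sum_{j=1}^n\Bigl(\|\dx^jA\|_{\mathcal M}+\|\dx^jS'\|_{\mathcal M}\Bigr)\le N.
\label{eq:class}
\end{align}
Here $\|\cdot\|_{\mathcal M}$ is the total variation norm of a measure. The derivatives of $A$ and $S'$ of orders $1,\dots,n-1$ are then bounded by $N$ in $L^1$ and in $L^\infty$, and the datum \eqref{eq:data} lies in $H^1$.

For fixed $\eps$, the equation \eqref{eq:NLS} is globally well-posed in $H^1(\RR)$, with continuous dependence on the data~\cite{Cazenave}, and it preserves the Schwartz class~\cite{HNT}. The main result of this subsection is as follows.

\begin{theorem}\label{thm:cone}
There exist $C,\eps_0>0$, depending only on $n,\kappa,N$, with the following property. Assume that $(A,S)$ and $(\tilde A,\tilde S)$ belong to $\WW_n(\kappa,N)$ and coincide on an interval $(x_-,x_+)$, which may be unbounded. Then for $\eps\le\eps_0$ the corresponding solutions obey
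\[
|\psi(x,t)-\tilde\psi(x,t)|\le C\eps^{n-1}
\qquad\text{whenever}\qquad x_-+14\kappa|t|\le x\le x_+-14\kappa|t|.
\]
\end{theorem}

The constants do not depend on $t$ or on the interval, and the data may depend on $\eps$. The number $14$ is not meant to be optimal.

\begin{remark}
Let $S=0$ and $A=\chi\sech x$, where $\chi\in C_c^\infty(\RR;[0,1])$ equals $1$ on $[-L,L]$. In the triangle $|x|+14|t|\le L$ the solution agrees, to all orders in $\eps$, with the solution issuing from $\sech x$. Thus on a given bounded set the asymptotics of \cite{KMM} for $\sech x$, including those beyond breaking, hold also for this compactly supported datum once $L$ is large.
\end{remark}

\begin{remark}
Jump discontinuities cannot be allowed. By \cite[Theorem~1]{JM}, the edges of the square barrier shift the phase inside the barrier by an amount of order one.
\end{remark}

The proof of Theorem~\ref{thm:cone} has the following steps:
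\begin{itemize}
\item In subsection~\ref{sec:Lax} we reduce to smooth data and recall the Lax pair.
\item In subsection~\ref{sec:Weyl} we estimate the Weyl functions of the initial datum.
\item In subsection~\ref{sec:formula} we derive the formula for the difference of two solutions.
\item In subsection~\ref{sec:growth} we bound the time evolution of the Lax pair and conclude.
\end{itemize}
Throughout, $\jl=(1+|\lambda|^2)^{1/2}$, $f^*(\lambda)=\overline{f(\bar\lambda)}$, and $\sigma_2,\sigma_3$ are the Pauli matrices. Matrices are measured in the operator norm. The constants $C$ are independent of $\eps,x,t,\lambda$, whereas expansions as $\lambda\to\infty$ are taken with $\eps,x,t$ fixed.

\subsubsection{Reductions and the Lax pair}\label{sec:Lax}
By the symmetry $\psi(x,t)\mapsto\overline{\psi(x,-t)}$ we may take $t\ge0$.

We may also assume that $A\in C_c^\infty$ and $S\in C^\infty$. Indeed, mollify $A$ and $S$ at scale $1/k$ with a nonnegative kernel, and multiply the amplitude by a cutoff at scale $k$. For large $k$ the new pair lies in $\WW_n(\kappa,N+1)$. The amplitudes, phases and velocities converge uniformly, and for fixed $\eps$ the data \eqref{eq:data} converge in $H^1$. Hence the solutions converge locally uniformly. An interval on which two data coincide, or a bounded interval on which they are constant, is only shortened by $O(1/k)$. Since our bounds are uniform in $k$, they pass to the limit.

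The Lax pair of \eqref{eq:NLS} is $\eps\dx w=Uw$, $\eps\dt w=Vw$, where
\begin{align}
U=\begin{pmatrix}-i\lambda&\psi\\-\bar\psi&i\lambda\end{pmatrix},\qquad
V=\lambda U+\frac i2\begin{pmatrix}|\psi|^2&\eps\dx\psi\\ \eps\dx\bar\psi&-|\psi|^2\end{pmatrix}.
\label{eq:Lax}
\end{align}
For any smooth $\psi$, with $f$ denoting the left side of \eqref{eq:NLS}, we have
\begin{align}
\eps\dt U-\eps\dx V+[U,V]=-i\begin{pmatrix}0&f\\ \bar f&0\end{pmatrix}.
\label{eq:curvature}
\end{align}
Both $U$ and $V$ are trace-free, are anti-Hermitian for real $\lambda$, and are invariant under the involution $X\mapsto\sigma_2X^*\sigma_2$, with $*$ acting entrywise.

We use the following standard facts about a Schwartz solution $\psi$ (cf.~\cite[Part~I, Chapter~I]{FT}). There is a Jost matrix $J(x,t,\lambda)$, holomorphic for $\Im\lambda>0$ and continuous for $\Im\lambda\ge0$, such that $Je^{-i(\lambda x+\lambda^2t)\sigma_3/\eps}$ solves both equations of the Lax pair. Its first column tends to $(1,0)^T$ as $x\to-\infty$, and its second column tends to $(0,1)^T$ as $x\to+\infty$. As $\lambda\to\infty$ in the closed upper half-plane,
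\begin{align}
J=I+\lambda^{-1}J_1+O(\lambda^{-2}),\qquad 2i(J_1)_{12}=\psi,\quad 2i(J_1)_{21}=\bar\psi.
\label{eq:Jost}
\end{align}

\subsubsection{Estimates on the Weyl functions}\label{sec:Weyl}
Let $\psi_0=Ae^{iS/\eps}$. The ratio $w_1/w_2$ of the components of a solution to $\eps\dx w=Uw$ at $t=0$ obeys
\begin{align}
\eps\dx m=\psi_0-2i\lambda m+\bar\psi_0m^2.
\label{eq:Riccati}
\end{align}
The {\em Weyl function} $m(x,\lambda)$ is the solution of \eqref{eq:Riccati} that vanishes to the right of the support of $A$ if $\Im\lambda\ge0$, and to the left of it if $\Im\lambda\le0$. For real $\lambda$ this defines two functions $m^+$ and $m^-$, the boundary values from above and from below. Statements about $m$ refer to both.

Denote
\[
\Sigma=\overline{\bigl\{-\tfrac12S'(x)+i\tau A(x): x\in\RR,\ -1\le\tau\le1\bigr\}}\subseteq\{|\lambda|\le\kappa\},
\]
and for $\lambda\notin\Sigma$ set
\[
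\zeta=\lambda+\frac12S'(x),\qquad \mu=\zeta\sqrt{1+A(x)^2/\zeta^2},\qquad p_0=\frac{A(x)}{i(\zeta+\mu)},
\]
with the principal square root. Then
\begin{align}
A-2i\zeta p_0+Ap_0^2=0,\qquad -2i\zeta+2Ap_0=-2i\mu,\qquad 1+p_0p_0^*=\frac{2\mu}{\zeta+\mu}.
\label{eq:p0}
\end{align}

If $A(x)\ne0$, write $\zeta=\frac{|A|}2(z-z^{-1})$ and $\mu=\frac{|A|}2(z+z^{-1})$ with $|z|>1$. We find that $\Im\mu=(1-A^2/h^2)^{1/2}\Im\lambda$, where $h=\frac{|A|}2(|z|+|z|^{-1})\ge|\zeta|$. Thus $\Im\mu$ has the sign of $\Im\lambda$. Since $|\lambda|\ge2\kappa$ implies $|\zeta|\ge2|A|$, we also have
\begin{align}
2|\Im\mu|\ge\sqrt3\,|\Im\lambda|\qquad\text{for }|\lambda|\ge2\kappa.
\label{eq:Immu}
\end{align}

\begin{lemma}[\bf Locality of the Weyl function]\label{lem:Weyl}
Let $\delta>0$. There exist $C,\eps_0>0$, depending on $n,\kappa,N,\delta$, such that the following holds for $\eps\le\eps_0$ and $\dist(\lambda,\Sigma)\ge\delta$.

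{\rm(i)} The function $m$ is defined for all $x\in\RR$, and
\[
|e^{-iS/\eps}m-p_0|\le C\eps,\qquad\qquad |m^+-m^-|\le C\eps^{n-1}\jl^{-n}\quad\text{for real }\lambda.
\]

{\rm(ii)} Let $\tilde m$ correspond to a second pair, satisfying the same assumptions, that coincides with $(A,S)$ on $[x-R,x+R]$, where $R>0$. Then
\[
|m(x,\lambda)-\tilde m(x,\lambda)|\le C\eps^{n-1}\exp\Bigl(-\frac{2R}\eps\min_{|y-x|\le R}|\Im\mu(y,\lambda)|\Bigr).
\]

{\rm(iii)} If $A$ is constant and $S=0$ on $[x-R,x+R]$, the same bound holds for $|m-p_0|$ at $x$.
\end{lemma}

\begin{proof}
We treat $\Im\lambda\ge0$. In the other case one integrates in the opposite direction. The function $w=e^{-iS/\eps}m$ obeys
\begin{align}
\eps w'=A-2i\zeta w+Aw^2.
\label{eq:w}
\end{align}
Define $P=\sum_{j=0}^{n-1}\eps^jp_j$, where
\[
p_j=\frac1{2i\mu}\Bigl(A\sum_{k=1}^{j-1}p_kp_{j-k}-p_{j-1}'\Bigr),\qquad 1\le j\le n-1.
\]
By \eqref{eq:p0}, the residual of $P$ in \eqref{eq:w} is
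\[
\mathcal R=\eps P'-A+2i\zeta P-AP^2=\eps^np_{n-1}'-A\sum_{\substack{1\le k,l\le n-1\\ k+l\ge n}}\eps^{k+l}p_kp_l.
\]

We have $|\mu|,|\zeta+\mu|\ge\max\{\delta,|\lambda|-\kappa\}$. By induction, for $j\ge1$ the function $p_j$ is a sum of products of derivatives of $A$ and $S'$ of total order $j$. The coefficients are smooth functions of $(A,\zeta)$ that are $O(\jl^{-j-1})$ together with their derivatives. In each product we bound a factor of highest order in $L^1$ and the others in $L^\infty$. Setting $b=2A(P-p_0)/\eps$ and $g=iA/(2\mu)$, we obtain
\begin{align}
\|\mathcal R\|_{L^1}\le C\eps^n\jl^{-n},\qquad
\|b\|_{L^1}+\|g'\|_{L^1}+\|g\|_{L^\infty}\le C,\qquad |P-p_0|\le C\eps.
\label{eq:coeff}
\end{align}

The difference $v=w-P$ solves $\eps v'=(-2i\mu+\eps b)v+Av^2-\mathcal R$. We remove the large quadratic term by the substitution $\eta=v/(1+gv)$, which gives
\begin{align}
\eps\eta'=(-2i\mu+\eps b)\eta-\eps(bg+g')\eta^2-\mathcal R(1-g\eta)^2.
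\label{eq:eta}
\end{align}
To the right of the support of $A$ we have $\eta=0$. Since $\Re(-2i\mu)=2\Im\mu\ge0$, the leading term in \eqref{eq:eta} does not increase $|\eta|$ as $x$ decreases. As long as $|\eta|\le1$, the Gr\"onwall inequality and \eqref{eq:coeff} yield
\begin{align}
|\eta|\le C\eps^{-1}\|\mathcal R\|_{L^1}\le C\eps^{n-1}\jl^{-n}.
\label{eq:eta:bound}
\end{align}
For small $\eps$ this bound therefore holds on all of $\RR$, and so does the same bound for $v=\eta/(1-g\eta)$. As $P$ is the same for $m^+$ and $m^-$, we obtain (i).

In the setting of (ii), $\eta$ and $\tilde\eta$ solve the same equation \eqref{eq:eta} on $[x,x+R]$. Their difference obeys
\[
\eps(\eta-\tilde\eta)'=(-2i\mu+\eps\beta)(\eta-\tilde\eta),\qquad \|\beta\|_{L^1}\le C.
\]
We integrate from $x+R$ to $x$ and use \eqref{eq:eta:bound} at $x+R$. This proves (ii). In the setting of (iii), we have $P=p_0$ and $\mathcal R=0$ on $[x,x+R]$, so the same argument applies with $\tilde\eta=0$.
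\end{proof}

\subsubsection{The difference of two solutions}\label{sec:formula}
Let $\Gamma$ be a positively oriented circle or ellipse, symmetric about $\RR$, that surrounds $\Sigma$ at distance at least $\delta$. Denote by $\Omega$ its closed exterior and by $\Gamma_\RR=\Omega\cap\RR$ the two real rays, oriented to the right. We call a function {\em sectionally holomorphic} if it is holomorphic inside the upper and the lower half of $\Omega$ and continuous up to the boundary of each. Its boundary values on $\Gamma_\RR$ carry superscripts $\pm$.

Fix a point $x_0$, and define
\[
W(\lambda)=\begin{pmatrix}1&m(x_0,\lambda)\\-m^*(x_0,\lambda)&1\end{pmatrix},\qquad\lambda\in\Omega.
\]
This matrix is sectionally holomorphic. By Lemma~\ref{lem:Weyl}(i) and the last identity in \eqref{eq:p0}, for small $\eps$ we have
\begin{align}
\|W\|+\|W^{-1}\|\le C\ \text{ on }\Omega,\qquad
\|W^+-W^-\|\le C\eps^{n-1}\jl^{-n}\ \text{ on }\Gamma_\RR.
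\label{eq:W}
\end{align}

Let $\Phi(t,\lambda)$ solve
\[
\eps\dt\Phi=V(x_0,t,\lambda)\Phi,\qquad \Phi(0,\lambda)=I.
\]
Then $\Phi$ is entire in $\lambda$ and {\em unitary for real $\lambda$}. Also $\det\Phi=1$, so that $\|\Phi^{-1}\|=\|\Phi\|$. Finally, set
\begin{align}
M=\Phi\,W e^{i\lambda^2t\sigma_3/\eps}.
\label{eq:M}
\end{align}

For $\Im\lambda\ge0$, the columns of $W$ are multiples of those of $J(x_0,0,\lambda)$. That is, $J(x_0,0)=W\Delta$, where $\Delta=\diag(J_{11},J_{22})(x_0,0)$. The matrix $\Delta$ is invertible, since the columns of $J$ do not vanish. The $t$-equation gives $J(x_0,t)=\Phi J(x_0,0)e^{i\lambda^2t\sigma_3/\eps}$, and hence $M=J(x_0,t)\Delta^{-1}$. By \eqref{eq:Jost} and the symmetry $M=\sigma_2M^*\sigma_2$, in each half of $\Omega$ we have
\begin{align}
M=I+\lambda^{-1}M_1^\pm+O(\lambda^{-2}),\qquad 2i(M_1^\pm)_{12}=\psi(x_0,t).
\label{eq:M:asymp}
\end{align}

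\begin{lemma}[\bf Comparison formula]\label{lem:formula}
Fix $t$, and let $\Psi$ be sectionally holomorphic and invertible. Assume that $\Psi e^{i\lambda^2t\sigma_3/\eps}$ has an expansion \eqref{eq:M:asymp} with a number $\tilde\psi$ in place of $\psi(x_0,t)$. Set $E=\Phi W\Psi^{-1}$. Then for every entire matrix function $G$,
\begin{align}
\pi\bigl(\psi(x_0,t)-\tilde\psi\bigr)=\oint_\Gamma(E-G)_{12}\,d\lambda-\int_{\Gamma_\RR}(E^+-E^-)_{12}\,d\lambda.
\label{eq:formula}
\end{align}
\end{lemma}

\begin{proof}
Since $E=M(\Psi e^{i\lambda^2t\sigma_3/\eps})^{-1}$, we have $E_{12}=(\psi(x_0,t)-\tilde\psi)/(2i\lambda)+O(\lambda^{-2})$ in both halves of $\Omega$. The integral of $E_{12}$ over a large circle thus tends to the left side of \eqref{eq:formula}. We apply the Cauchy theorem in each half of the region between $\Gamma$ and this circle, and use $\oint_\Gamma G\,d\lambda=0$.
\end{proof}

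\subsubsection{Growth in time and conclusion of the proof}\label{sec:growth}
The matrix $V$ contains $\psi$, for which we have no pointwise bound that is uniform in $\eps$. The next estimate does not need one.

\begin{lemma}[\bf Growth of the fundamental matrix]\label{lem:growth}
Let $K\ge2\kappa$. There exist $C,\eps_0>0$, depending on $n,\kappa,N,K$, such that
\[
\|\Phi(t,\lambda)\|\le C\exp\bigl(6Kt\,|\Im\lambda|/\eps\bigr)
\]
for all $\eps\le\eps_0$, $t\ge0$, and $|\lambda|\le K$.
\end{lemma}

\begin{proof}
By symmetry we may take $\Im\lambda\ge0$. Let $\Gamma=\{|\lambda|=K\}$. The function $h_1=\log\|\Phi\|$ is nonnegative, subharmonic and locally Lipschitz, and it vanishes on $\RR$. Hence
\[
B=\eps\sup\bigl\{h_1(\lambda)/\Im\lambda:\ |\lambda|\le K,\ \Im\lambda>0\bigr\}
\]
is finite. By \eqref{eq:M:asymp}, the function $h_2=\log\|M\|$ is subharmonic and bounded above in the upper half of $\Omega$. By \eqref{eq:W} and \eqref{eq:M}, there we have
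\begin{align}
|h_1-h_2|\le C+2|\lambda|t\,\Im\lambda/\eps.
\label{eq:h12}
\end{align}
Thus $h_2\le C$ on $\Gamma_\RR$, and $h_2\le C+(B+2Kt)\Im\lambda/\eps$ on the arc $|\lambda|=K$. Since $\Im\lambda/|\lambda|^2$ is harmonic, the maximum principle gives
\[
h_2\le C+\frac{B+2Kt}{\eps}\,\frac{K^2\Im\lambda}{|\lambda|^2},\qquad |\lambda|\ge K.
\]

We evaluate this on the arc $|\lambda|=2K$ and use \eqref{eq:h12} again. On that arc,
\[
h_1\le C+\Bigl(\frac B4+\frac92Kt\Bigr)\frac{\Im\lambda}\eps.
\]
Now apply the maximum principle to $h_1$ in the half-disc of radius $2K$. The same inequality holds throughout the half-disc, with $C$ replaced by $C\omega(\lambda)$, where $\omega$ is the harmonic measure of the arc. By reflection, $\omega(\lambda)\le C\Im\lambda$ for $|\lambda|\le K$. Therefore
\[
B\le\frac B4+\frac92Kt+C\eps,
\]
which gives $B\le6Kt+C\eps$ and proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cone}]
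Assume that the data coincide on $[x_0-R,x_0+R]$, where $R>14\kappa t$. The boundary of the triangle is then covered by continuity. We use Lemma~\ref{lem:formula} with
\[
\Gamma=\{|\lambda|=2\kappa\},\qquad \Psi=\tilde\Phi\tilde W,\qquad G=\Phi\tilde\Phi^{-1},
\]
where tildes refer to the second solution.

On $\Gamma_\RR$ the matrices $\Phi$ and $\tilde\Phi$ are unitary. Hence \eqref{eq:W} gives $\|E^+-E^-\|\le C\eps^{n-1}\jl^{-n}$, which is integrable since $n\ge2$.

On $\Gamma$ we have $E-G=\Phi(W-\tilde W)\tilde W^{-1}\tilde\Phi^{-1}$. Using Lemma~\ref{lem:Weyl}(ii), \eqref{eq:Immu}, and Lemma~\ref{lem:growth} for both solutions, we get
\[
\|E-G\|\le C\eps^{n-1}\exp\Bigl(\frac{(24\kappa t-\sqrt3R)|\Im\lambda|}{\eps}\Bigr)\le C\eps^{n-1},
\]
because $14\sqrt3>24$. The theorem follows from \eqref{eq:formula}.
\end{proof}

\subsection{Data with a plateau}
When the common part of the data is constant, a better choice of $\Gamma$ yields the speed found in \cite{JM}.

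\begin{theorem}\label{thm:plateau}
Let $(A,S)\in\WW_n(\kappa,N)$ satisfy $A=q>0$ and $S=0$ on $[-L,L]$. Assume that $\Sigma$ lies strictly inside the ellipse
\[
\Gamma=\bigl\{2(\Re\lambda)^2+\tfrac23(\Im\lambda)^2=q^2\bigr\},
\]
as is the case if $S\equiv0$ and $|A|\le q$. Then there exist $C,\eps_0>0$, depending only on $n,\kappa,N,q$, and $\dist(\Sigma,\Gamma)$, such that for $\eps\le\eps_0$ we have
\[
|\psi(x,t)-qe^{iq^2t/\eps}|\le C\eps^{n-1}\qquad\text{whenever}\qquad |x|+2\sqrt2\,q|t|\le L.
\]
\end{theorem}

For the square barrier the sides of this triangle are the exact breaking curves~\cite{JM}. We do not prove here that the triangle is maximal within $\WW_n(\kappa,N)$.

\begin{proof}
Let $R=L-|x_0|>2\sqrt2\,qt$, and let $\mu$ and $p_0$ be those of the constant pair $(q,0)$. The fundamental matrix of the plane wave is
\[
\tilde\Phi=e^{iq^2t\sigma_3/(2\eps)}\,W_q\,e^{-i\lambda\mu t\sigma_3/\eps}\,W_q^{-1},\qquad
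W_q=\begin{pmatrix}1&p_0\\p_0&1\end{pmatrix}.
\]
It is entire, and unitary for real $\lambda$. Note that $p_0=-p_0^*$, and that $W_q$ is holomorphic in $\Omega$, with a bounded inverse. Since $\lambda\mu=\lambda^2+q^2/2+O(\lambda^{-2})$, Lemma~\ref{lem:formula} applies with $\Psi=\tilde\Phi W_q$, $\tilde\psi=qe^{iq^2t/\eps}$, and $G=\Phi\tilde\Phi^{-1}$. As before, $\|E^+-E^-\|\le C\eps^{n-1}\jl^{-n}$ on $\Gamma_\RR$.

On $\Gamma$ we have
\[
\lambda=\frac q2\bigl(\sqrt2\cos\vartheta+i\sqrt6\sin\vartheta\bigr),\qquad
\mu=\frac q2\bigl(\sqrt6\cos\vartheta+i\sqrt2\sin\vartheta\bigr),
\]
and thus $\Im(\lambda\mu)=2\sqrt2\,q\cos\vartheta\,\Im\mu$. Write $E-G=G\Theta$, where $\Theta=\tilde\Phi(WW_q^{-1}-I)\tilde\Phi^{-1}$. By Lemma~\ref{lem:Weyl}(iii),
\[
\|\Theta\|\le C\eps^{n-1}\exp\Bigl(\frac{2t|\Im(\lambda\mu)|-2R|\Im\mu|}{\eps}\Bigr)\le C\eps^{n-1}.
\]

It remains to bound $G$. For $\lambda$ inside $\Gamma$, the proof of Lemma~\ref{lem:formula}, applied to $E(\xi)/(\xi-\lambda)$, gives
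\[
G(\lambda)=I-\frac1{2\pi i}\oint_\Gamma\frac{G(\xi)\Theta(\xi)}{\xi-\lambda}\,d\xi
+\frac1{2\pi i}\int_{\Gamma_\RR}\frac{E^+(\xi)-E^-(\xi)}{\xi-\lambda}\,d\xi.
\]
The boundary values of the Cauchy integral define bounded operators on $L^2(\Gamma\cup\Gamma_\RR)$ (cf.~\cite{David}). Letting $\lambda$ tend to $\Gamma$, we obtain
\[
\|G\|_{L^2(\Gamma)}\le C+C\eps^{n-1}\|G\|_{L^2(\Gamma)}.
\]
The left side is finite, so it is at most $C$ for small $\eps$. Now \eqref{eq:formula} concludes the proof.
\end{proof}

\section{The main results for locally analytic data}\label{sec:WKB}

We first state a normalized version of the result, at a single point.

\begin{theorem}\label{thm:WKB:particular}
Let $(A,S)\in\WW_2(\kappa,N)$. Assume that the restrictions of $A$ and $S'$ to $(-10,10)$ extend holomorphically to the disc $\{|x|<10\}$, where they are bounded by $H$. There exist $T,C,\eps_0>0$, depending only on $\kappa,N,H$, such that \eqref{eq:WKB} has a real-analytic solution $(a,\phi)$ for $|x|\le1$, $|t|\le T$, and
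\[
|\psi(0,t)-a(0,t)e^{i\phi(0,t)/\eps}|\le C\eps,\qquad |t|\le T,\quad \eps\le\eps_0.
\]
\end{theorem}

The general statement follows by scaling.

\begin{theorem}\label{thm:WKB:general}
Let $(A,S)\in\WW_2(\kappa,N)$ and $H>0$. Let $I\subseteq\RR$, and assume that for each $x\in I$ the functions $A$ and $S'$ extend holomorphically, with bound $H$, to the disc with center $x$ and radius $r(x)\in(0,1]$. There exist $c,C>0$, depending only on $\kappa,N,H$, such that \eqref{eq:WKB} has a real-analytic solution $(a,\phi)$ in a neighborhood of
\[
\mathcal D=\{(x,t):x\in I,\ |t|\le c\,r(x)\},
\]
and
\[
|\psi(x,t)-a(x,t)e^{i\phi(x,t)/\eps}|\le\frac{C\eps}{r(x)}\qquad\text{for }(x,t)\in\mathcal D\text{ and }\eps\le c\,r(x).
\]
\end{theorem}

Suppose, for instance, that the data are piecewise analytic, and that each piece extends to a bounded holomorphic function on a complex $r_0$-neighborhood of its interval, where $r_0\le1$. Then we may take $r(x)$ to be the smaller of $r_0$ and the distance to the junction points. For $A=e^{-|x|}$ and $S=0$, the WKB approximation thus holds for $|t|\le c\min\{|x|,1\}$, $x\neq0$. We make no claim about the solution inside the excluded cones.

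\begin{corollary}\label{cor:iff}
Let $(A,S)\in\WW_2(\kappa,N)$ and $A(x_0)\ne0$. The following are equivalent.

{\rm(a)} The functions $A$ and $S$ are real-analytic near $x_0$.

{\rm(b)} In a neighborhood of $(x_0,0)$ there is a real $C^3$ solution $(a,\phi)$ of \eqref{eq:WKB} such that $\psi-ae^{i\phi/\eps}\to0$ uniformly as $\eps\to0$.
\end{corollary}

Theorem~\ref{thm:cone} does not imply these statements, since an analytic germ cannot in general be continued to a globally analytic datum. We proceed as follows:
\begin{itemize}
\item In subsection~\ref{sec:approx} we construct a local solution of \eqref{eq:NLS} up to an exponentially small error.
\item In subsection~\ref{sec:eigen} we attach to it a matrix $\Psi$ as in Lemma~\ref{lem:formula}.
\item In subsection~\ref{sec:match} we match it with the exact solution, proving Theorem~\ref{thm:WKB:particular}.
\item In subsection~\ref{sec:general} we deduce Theorem~\ref{thm:WKB:general} and Corollary~\ref{cor:iff}.
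\end{itemize}

We again assume that $t\ge0$, $A\in C_c^\infty$, and $S\in C^\infty$. To justify this, we join the original data to the approximations from subsection~\ref{sec:Lax} using a cutoff that equals $1$ on $[-9.5,9.5]$ and is supported in $(-10,10)$. The data do not change on $[-9.5,9.5]$, and $\kappa,N$ increase by at most $1$. We keep the same names for these constants.

\subsection{Construction of the approximate solution}\label{sec:approx}
For $1\le s\le9$, let $X_s$ be the Banach algebra of power series $f=\sum f_kx^k$ with the norm
\[
\|f\|_s=\sum_{k\ge0}|f_k|s^k.
\]
We have $\|A\|_9+\|S'\|_9\le CH$, and $\|\dx f\|_s\le(s'-s)^{-1}\|f\|_{s'}$ for $s<s'$. Let $\Pi$ be the projection onto the terms of degree $k\le1/\eps$, and set
\[
D=\eps\dx\Pi,\qquad\gamma=\frac1{10}.
\]
Since $\log(9/8)>\gamma$, we have
\begin{align}
\|Df\|_s\le\|f\|_s,\qquad
\|\dx^j(1-\Pi)f\|_{s-1}\le Ce^{-\gamma/\eps}\|f\|_s\quad (j=1,2,\ \ 2\le s\le9).
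\label{eq:Pi}
\end{align}

Consider the system
\begin{align}
\begin{split}
&\dt\tilde u+\tilde u\dx\tilde u=\dx(a_1^2+a_2^2),\\
&\dt a_1+\tilde u\dx a_1+\tfrac12a_1\dx\tilde u=-\tfrac12\dx Da_2,\\
&\dt a_2+\tilde u\dx a_2+\tfrac12a_2\dx\tilde u=\tfrac12\dx Da_1,
\end{split}
\label{eq:truncated}
\end{align}
with the data $(S',A,0)$. Because of the truncation, it loses only one derivative, uniformly in $\eps$.

We use the abstract Cauchy--Kowalewski theorem~\cite{Nishida} in the following form. Let $F$ be a polynomial map from $X_{s'}^3$ to $X_s^3$ for all $s<s'$, with $F(0)=0$, whose Lipschitz constant on the ball of radius $2C_0$ is at most $C_1/(s'-s)$. If $\|y_0\|_9\le C_0$, then $\dt y=F(y)$, $y(0)=y_0$ has a unique solution, holomorphic for $|t|\le T$, with $\|y\|_8\le2C_0$. The time $T$ depends only on $C_0$ and $C_1$.

Thus \eqref{eq:truncated} has a solution bounded in $X_8$, with time derivative bounded in $X_7$, on a time interval independent of $\eps$. It is real for real $x$ and $t$. Replacing $D$ by $0$, we obtain a solution $(u,a,0)$. Set
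\[
\phi=S+\int_0^t\Bigl(a^2-\frac{u^2}2\Bigr)d\tau,\qquad
\tilde\phi=S+\int_0^t\Bigl(a_1^2+a_2^2-\frac{\tilde u^2}2\Bigr)d\tau.
\]
Then $\dx\phi=u$, $\dx\tilde\phi=\tilde u$, and $(a,\phi)$ is a real-analytic solution of \eqref{eq:WKB}. With $\tilde a=a_1+ia_2$, the approximate solution is
\[
\tilde\psi=\tilde ae^{i\tilde\phi/\eps}.
\]
By \eqref{eq:truncated} and \eqref{eq:Pi}, its residual $f$ in \eqref{eq:NLS} obeys
\begin{align}
e^{-i\tilde\phi/\eps}f=\frac{\eps^2}2\dx^2(1-\Pi)\tilde a,\qquad
\|e^{-i\tilde\phi/\eps}f\|_7\le Ce^{-\gamma/\eps}.
\label{eq:residual}
\end{align}
For complex $x$, complex conjugates are understood as the holomorphic extensions of their values for real $x$. For example, $\overline{\tilde a}=a_1-ia_2$.

We next compare the two solutions. Suppose that $y$ is bounded in $X_8$ and solves $\dt y=\mathcal L(t)y+h$, $y(0)=0$, where $\|\mathcal L(t)\|_{X_{s'}\to X_s}\le C/(s'-s)$ for $s<s'\le8$. Dividing $[s-1,s]$ into $k$ equal parts, we bound the $k$-th iterate of the Duhamel operator from $X_s$ to $X_{s-1}$ by $(CkT)^k/k!\le(eCT)^k$. After reducing $T$, the Neumann series gives
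\[
\sup_t\|y\|_{s-1}\le C\sup_t\|h\|_s.
\]
In the third equation of \eqref{eq:truncated} the source is $O(\eps)$ in $X_7$, and so $\|a_2\|_6\le C\eps$. The pair $(\tilde u-u,a_1-a)$ then solves a linear system of the above form, with the source $(\dx(a_2^2),-\frac12\dx Da_2)=O(\eps^2)$ in $X_5$. Hence this pair is $O(\eps^2)$ in $X_4$, and so is $\tilde\phi-\phi$. We conclude that
\begin{align}
|\tilde\psi(0,t)-a(0,t)e^{i\phi(0,t)/\eps}|\le C\eps.
\label{eq:approx}
\end{align}

\subsection{Construction of the approximate eigenfunctions}\label{sec:eigen}
Let $K\ge4\kappa$ be a large constant, depending on $\kappa$ and $H$. By \eqref{eq:Pi}, for $|\lambda|\ge K$ the equation
\begin{align}
p=\frac1{2i\lambda}\bigl(\tilde a+\overline{\tilde a}\,p^2-i\tilde up-Dp\bigr)
\label{eq:p}
\end{align}
is solved by contraction in the unit ball of $X_8$. The solution is holomorphic in $1/\lambda$, and $p=\tilde a/(2i\lambda)+O(\lambda^{-2})$. It is also the unique solution in the unit ball of $X_7$. The implicit function theorem in that space gives the second bound in
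\begin{align}
\|p\|_8\le C|\lambda|^{-1},\qquad \|\dt p\|_7\le C|\lambda|^{-1}.
\label{eq:p:bounds}
\end{align}

Let $\tilde m=pe^{i\tilde\phi/\eps}$, and let $\tilde U,\tilde V$ be the matrices \eqref{eq:Lax} of $\tilde\psi$. For a trace-free matrix $Q$, denote $F_Q(m)=Q_{12}+2Q_{11}m-Q_{21}m^2$. The residuals of $\tilde m$ in the Riccati equations of the Lax pair are
\[
\mathcal X=\eps\dx\tilde m-F_{\tilde U}(\tilde m),\qquad
\mathcal Y=\eps\dt\tilde m-F_{\tilde V}(\tilde m).
\]
By \eqref{eq:p}, we have
\begin{align}
e^{-i\tilde\phi/\eps}\mathcal X=\eps\dx(1-\Pi)p,
\label{eq:X}
\end{align}
which is exponentially small. We show that the same is true of $\mathcal Y$.

\begin{lemma}[\bf The time equation]\label{lem:Y}
For $|\lambda|\ge K$ and $0\le t\le T$ we have $\|e^{-i\tilde\phi/\eps}\mathcal Y\|_6\le Ce^{-\gamma/\eps}$.
\end{lemma}

\begin{proof}
Let $Z=\eps\dt\tilde U-\eps\dx\tilde V+[\tilde U,\tilde V]$. Cross-differentiating, and using the identity $F_U'F_V-F_V'F_U=F_{[U,V]}$, where the prime denotes $d/dm$, we find
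\[
\eps\dx\mathcal Y-F_{\tilde U}'(\tilde m)\mathcal Y=\eps\dt\mathcal X-F_{\tilde V}'(\tilde m)\mathcal X+F_Z(\tilde m).
\]
Let $y=e^{-i\tilde\phi/\eps}\mathcal Y$, and let $h$ be the right side multiplied by $e^{-i\tilde\phi/\eps}$. The exponentials cancel in each term of $y$ and $h$.

By \eqref{eq:p:bounds} we have $\|y\|_7\le C|\lambda|$ and $\|F_{\tilde V}'(\tilde m)\|_7\le C|\lambda|^2$. Combining \eqref{eq:X} with \eqref{eq:Pi} and \eqref{eq:p:bounds}, and \eqref{eq:curvature} with \eqref{eq:residual}, we obtain $\|h\|_6\le C|\lambda|e^{-\gamma/\eps}$. The equation for $y$ reads
\[
\bigl(2i\lambda+D+i\tilde u-2\overline{\tilde a}\,p\bigr)y=h-\eps\dx(1-\Pi)y.
\]
By \eqref{eq:Pi}, its right side is at most $C|\lambda|e^{-\gamma/\eps}$ in $X_6$. If $K$ is large, the operator on the left has an inverse of norm at most $|\lambda|^{-1}$ on $X_6$, and the lemma follows.
\end{proof}

We now fix $K$, large enough that also $\|p\|_8\le1/2$, and take $\Gamma=\{|\lambda|=K\}$. At $x=0$ define
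\[
\tilde W=\begin{pmatrix}1&\tilde m\\-\tilde m^*&1\end{pmatrix},\qquad
d=\exp\Bigl(\frac1\eps\int_0^t\Bigl(\tilde V_{21}\tilde m-\frac i2|\tilde\psi|^2\Bigr)d\tau\Bigr),
\]
and
\[
\Psi=\tilde W\diag(d^*,d)\,e^{-i\lambda^2t\sigma_3/\eps}.
\]
These functions are holomorphic in $\Omega$, with no jump on $\RR$, and $\tilde W,\tilde W^{-1}$ are bounded. Since $\tilde m=\tilde\psi/(2i\lambda)+O(\lambda^{-2})$, the integrand in $d$ vanishes at $\lambda=\infty$. Hence $\Psi$ satisfies the assumptions of Lemma~\ref{lem:formula} with the number $\tilde\psi(0,t)$.

Differentiating the second column of $\Psi$, and using the symmetry for the first, we get
\begin{align}
\eps\dt\Psi=(\tilde V+\mathcal E)\Psi,\qquad
\mathcal E=\begin{pmatrix}0&\mathcal Y\\-\mathcal Y^*&0\end{pmatrix}\tilde W^{-1},\qquad
\Psi|_{t=0}=\tilde W_0,
\label{eq:Psi}
\end{align}
where $\tilde W_0=\tilde W|_{t=0}$. By Lemma~\ref{lem:Y}, $\|\mathcal E\|\le Ce^{-\gamma/\eps}$ on all of $\Omega$.

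\subsection{Matching with the exact solution}\label{sec:match}

\begin{proof}[Proof of Theorem~\ref{thm:WKB:particular}]
Let $\tilde\Phi$ solve $\eps\dt\tilde\Phi=\tilde V(0,t,\lambda)\tilde\Phi$ with $\tilde\Phi(0)=I$. We apply Lemma~\ref{lem:formula} at $x_0=0$, with the above $\Psi$ and with $G=\Phi\tilde\Phi^{-1}$.

On $\Gamma_\RR$ the matrix $\tilde V$ is anti-Hermitian, and so \eqref{eq:Psi} gives
\[
\|\Psi^{-1}\|\le C\exp\bigl(CT\eps^{-1}e^{-\gamma/\eps}\bigr)\le C.
\]
As $\Phi$ is unitary there, \eqref{eq:W} yields
\begin{align}
\|E^+-E^-\|=\|\Phi(W^+-W^-)\Psi^{-1}\|\le C\eps\jl^{-2}.
\label{eq:rays}
\end{align}

On $\Gamma$ the Hermitian part of $\tilde V$ has norm at most $(2K+|\tilde\psi|)|\Im\lambda|$. Together with Lemma~\ref{lem:growth}, this shows that
\begin{align}
\|\Phi\|+\|\tilde\Phi\|\le C\exp\bigl(C_2t\,|\Im\lambda|/\eps\bigr)
\label{eq:both}
\end{align}
for some $C_2$ depending on $K$ and $H$. The matrix $\tilde\Phi^{-1}\Psi$ solves a linear equation with the coefficient $\eps^{-1}\tilde\Phi^{-1}\mathcal E\tilde\Phi$. We reduce $T$ so that
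\begin{align}
2C_2T\le\sqrt3,\qquad 2C_2KT\le\gamma/4.
\label{eq:T}
\end{align}
This coefficient is then $O(e^{-\gamma/(2\eps)})$, and consequently
\begin{align}
\Psi^{-1}=\bigl(\tilde W_0^{-1}+O(e^{-\gamma/(2\eps)})\bigr)\tilde\Phi^{-1}\qquad\text{on }\Gamma.
\label{eq:Psi:inverse}
\end{align}

It remains to compare $W$ with $\tilde W_0$ on $\Gamma$. Let $t=0$ and $x\in[-1,1]$. By \eqref{eq:p} and \eqref{eq:p0},
\[
(p-p_0)\bigl(-2i\zeta+A(p+p_0)\bigr)=Dp.
\]
The right side is $O(\eps)$ by \eqref{eq:p:bounds}, and the second factor on the left has modulus at least $2K-4\kappa\ge K$. Thus $p=p_0+O(\eps)$. By Lemma~\ref{lem:Weyl}(i), the function $w=e^{-iS/\eps}m$ also equals $p_0+O(\eps)$. Subtracting the equation for $p$ from \eqref{eq:w}, we obtain
\[
\eps(w-p)'=\bigl(-2i\mu+O(\eps)\bigr)(w-p)-\eps\dx(1-\Pi)p.
\]
We integrate to $x=0$, starting from $x=1$ if $\Im\lambda\ge0$ and from $x=-1$ if $\Im\lambda\le0$. By \eqref{eq:Immu} and \eqref{eq:Pi},
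\begin{align}
\|W-\tilde W_0\|\le C\eps\,e^{-\sqrt3|\Im\lambda|/\eps}+Ce^{-\gamma/\eps}.
\label{eq:match}
\end{align}

Combining \eqref{eq:both}--\eqref{eq:match}, on $\Gamma$ we have
\[
\|E-G\|\le Ce^{2C_2T|\Im\lambda|/\eps}\Bigl(\eps\,e^{-\sqrt3|\Im\lambda|/\eps}+e^{-\gamma/(2\eps)}\Bigr)\le C\eps.
\]
Inserting this and \eqref{eq:rays} in \eqref{eq:formula}, we get $|\psi(0,t)-\tilde\psi(0,t)|\le C\eps$. In view of \eqref{eq:approx}, the proof is complete.
\end{proof}

\subsection{The general case}\label{sec:general}

\begin{proof}[Proof of Theorem~\ref{thm:WKB:general}]
Let $x_0\in I$ and $\ell=r(x_0)/10$. The function $\psi(x_0+\ell x,\ell t)$ solves \eqref{eq:NLS} with the parameter $\eps/\ell$, the amplitude $A(x_0+\ell x)$, and the phase $S(x_0+\ell x)/\ell$. The $j$-th term of the sum in \eqref{eq:class} is multiplied by $\ell^{j-1}\le1$, so this pair belongs to $\WW_2(\kappa,N)$.

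Theorem~\ref{thm:WKB:particular} gives a real-analytic solution of \eqref{eq:WKB} on the rectangle $|x-x_0|\le\ell$, $|t|\le T\ell$, and the required estimate at $x=x_0$. Solutions on overlapping rectangles have the same Taylor series at $t=0$, and therefore coincide on the overlap.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:iff}]
If (a) holds, Theorem~\ref{thm:WKB:general} applies on a small interval around $x_0$ with a constant $r$, and we obtain (b). If (b) holds, then $(a^2,\dx\phi)$ is a $C^2$ solution of \eqref{eq:Euler}, which is elliptic near $(x_0,0)$. Such solutions of analytic elliptic systems of first order are real-analytic~\cite{Morrey}. Restricting to $t=0$ and using $A(x_0)\ne0$, we obtain (a).
\end{proof}

\begin{thebibliography}{99}

\bibitem{BT} M.~Bertola and A.~Tovbis, {\em Universality for the focusing nonlinear Schr\"odinger equation at the gradient catastrophe point: rational breathers and poles of the tritronqu\'ee solution to Painlev\'e~I}, Comm. Pure Appl. Math. {\bf 66} (2013).

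\bibitem{BilmanMiller} D.~Bilman and P.~D.~Miller, {\em A robust inverse scattering transform for the focusing nonlinear Schr\"odinger equation}, Comm. Pure Appl. Math. {\bf 72} (2019).

\bibitem{BM} G.~Biondini and D.~Mantzavinos, {\em Long-time asymptotics for the focusing nonlinear Schr\"odinger equation with nonzero boundary conditions at infinity and asymptotic stage of modulational instability}, Comm. Pure Appl. Math. {\bf 70} (2017).

\bibitem{CarlesGallo} R.~Carles and C.~Gallo, {\em WKB analysis of non-elliptic nonlinear Schr\"odinger equations}, arXiv:1811.07597.

\bibitem{Cazenave} T.~Cazenave, {\em Semilinear Schr\"odinger equations}, Courant Lecture Notes {\bf 10}, Amer. Math. Soc., 2003.

\bibitem{CM} S.~R.~Clarke and P.~D.~Miller, {\em On the semi-classical limit for the focusing nonlinear Schr\"odinger equation: sensitivity to analytic properties of the initial data}, Proc. R. Soc. Lond. A {\bf 458} (2002).

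\bibitem{David} G.~David, {\em Op\'erateurs int\'egraux singuliers sur certaines courbes du plan complexe}, Ann. Sci. \'Ecole Norm. Sup. {\bf 17} (1984).

\bibitem{FT} L.~D.~Faddeev and L.~A.~Takhtajan, {\em Hamiltonian methods in the theory of solitons}, Springer, 1987.

\bibitem{FHK} S.~Fujii\'e, N.~Hatzizisis, and S.~Kamvissis, {\em Semiclassical WKB problem for the non-self-adjoint Dirac operator}, arXiv:2603.09204.

\bibitem{Gerard} P.~G\'erard, {\em Remarques sur l'analyse semi-classique de l'\'equation de Schr\"odinger non lin\'eaire}, S\'eminaire sur les \'Equations aux D\'eriv\'ees Partielles 1992--1993, \'Ecole Polytechnique.

\bibitem{Grenier} E.~Grenier, {\em Semiclassical limit of the nonlinear Schr\"odinger equation in small time}, Proc. Amer. Math. Soc. {\bf 126} (1998).

\bibitem{HNT} N.~Hayashi, K.~Nakamitsu, and M.~Tsutsumi, {\em On solutions of the initial value problem for the nonlinear Schr\"odinger equations in one space dimension}, Math. Z. {\bf 192} (1986).

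\bibitem{JM} R.~Jenkins and K.~D.~T.-R.~McLaughlin, {\em Semiclassical limit of focusing NLS for a family of square barrier initial data}, Comm. Pure Appl. Math. {\bf 67} (2014); arXiv:1106.1699.

\bibitem{KMM} S.~Kamvissis, K.~D.~T.-R.~McLaughlin, and P.~D.~Miller, {\em Semiclassical soliton ensembles for the focusing nonlinear Schr\"odinger equation}, Ann. of Math. Stud. {\bf 154}, Princeton Univ. Press, 2003.

\bibitem{KWXZ} S.~Kotani, Y.~Wang, J.~Xu, and S.~Zhang, {\em Global flows for the cubic nonlinear Schr\"odinger equation without decay assumptions}, arXiv:2609.23324.

\bibitem{KMVW} I.~Kukavica, N.~Masmoudi, V.~Vicol, and T.~K.~Wong, {\em On the local well-posedness of the Prandtl and hydrostatic Euler equations with multiple monotonicity regions}, SIAM J. Math. Anal. {\bf 46} (2014).

\bibitem{Morrey} C.~B.~Morrey, {\em On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations.~I}, Amer. J. Math. {\bf 80} (1958).

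\bibitem{Nishida} T.~Nishida, {\em A note on a theorem of Nirenberg}, J. Differential Geom. {\bf 12} (1977).

\bibitem{Simon} B.~Simon, {\em A new approach to inverse spectral theory, I. Fundamental formalism}, Ann. of Math. {\bf 150} (1999).

\bibitem{Thomann} L.~Thomann, {\em Instabilities for supercritical Schr\"odinger equations in analytic manifolds}, J. Differential Equations {\bf 245} (2008).

\bibitem{TVZ} A.~Tovbis, S.~Venakides, and X.~Zhou, {\em On semiclassical (zero dispersion limit) solutions of the focusing nonlinear Schr\"odinger equation}, Comm. Pure Appl. Math. {\bf 57} (2004).

\bibitem{ZS} V.~E.~Zakharov and A.~B.~Shabat, {\em Exact theory of two-dimensional self-focusing and one-dimensional self-modulation of waves in nonlinear media}, Soviet Physics JETP {\bf 34} (1972).

\bibitem{Zhou} X.~Zhou, {\em Direct and inverse scattering transforms with arbitrary spectral singularities}, Comm. Pure Appl. Math. {\bf 42} (1989).

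\end{thebibliography}

\end{document}
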